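\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,microtype,hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cone}{Cone}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Cont}{\textup C}
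\newcommand*{\Contc}{\Cont_\textup c}
\newcommand*{\ess}{\mathrm{ess}}
\newcommand*{\red}{\mathrm r}
\newcommand*{\s}{\mathsf s}
\newcommand*{\rg}{\mathsf r}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}
\title[Comparison and mean dimension for \'etale groupoids]{Comparison
  and mean dimension for \'etale groupoids: the Phillips--Toms formula
  beyond the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the mean dimension of an \'etale groupoid with the
  uniform Rokhlin property is at most twice the radius of comparison
  of its essential \(\Cst\)-algebra.  The groupoid need not be
  Hausdorff, amenable or minimal.  Together with known upper bounds,
  this proves the Phillips--Toms conjecture for all free minimal
  actions of countably infinite abelian groups, and for all minimal
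  actions of countably infinite amenable groups that have a free
  finite-dimensional factor.  These crossed products are therefore
  classifiable exactly when the mean dimension vanishes.  We also
  compute the radius of comparison of simple AH~algebras with diagonal
  maps.  The main step is a transfer theorem, which reduces the
  problem to the recently settled case of a single minimal
  homeomorphism.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let \(H\) be an \'etale groupoid with compact Hausdorff unit
space~\(X\).  Kwa\'sniewski and Meyer~\cite{KM} showed that its
essential \(\Cst\)-algebra \(\Cst_\ess(H)\) is simple if \(H\) is
minimal and topologically free.  They also showed that pure
infiniteness of this algebra may then be tested on the positive
elements of \(\Cont(X)\).  In the presence of traces, the regularity
property that takes over from pure infiniteness is strict comparison.
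Its failure is measured by Toms's radius of
comparison~\(\rc\) (see~\cite{Toms}).  One would like to know whether
strict comparison may also be tested on \(\Cont(X)\), and what it
means for the dynamics.

The expected answer is the conjecture of Phillips and Toms that
\begin{equation}
  \label{eq:PT}
  \rc(\Cont(X)\rtimes G) = \tfrac12\mdim(X,G)
\end{equation}
for every free minimal action of a countably infinite amenable
group~\(G\) on a compact metrisable space~\(X\) (see~\cite{HP}).  Here
\(\mdim\) is the mean dimension of Gromov and
Lindenstrauss--Weiss~\cite{LW}.  The inequality~\(\le\) is fairly well
understood.  After the work of Elliott and Niu~\cite{EN} on~\(\Z\),
Niu~\cite{Niu22} derived it from the uniform Rokhlin property and a
comparison property for open sets.  These hypotheses have been
verified in many cases (see \cite{Niu24,Nar,GL}).

Much less is known about~\(\ge\).  Giol and Kerr~\cite{GK} found the
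first minimal homeomorphisms with positive radius of comparison.
Hirshberg and Phillips~\cite{HP} gave lower bounds for amenable groups
in terms of a rational cohomological substitute for mean dimension.
Mean dimension itself does not come with characteristic classes.  This
difficulty was overcome only recently in~\cite{OAI},
where~\eqref{eq:PT} is proved for \(G=\Z\).

We show that the lower bound for~\(\Z\) implies the lower bound for
all groupoids with enough Rokhlin towers.  Let \(\rc(H)\) be the
radius of comparison of \(\Cst_\ess(H)\) tested only on matrices over
\(\Cont(X)\).  This number, the uniform Rokhlin property and the mean
dimension of~\(H\) are defined in Section~\ref{sec:towers}.

\begin{mainthm}
  \label{the:transfer}
  Let \(H\) be a second countable \'etale groupoid with compact
  Hausdorff unit space and with the uniform Rokhlin property.  For
  each \(M<\mdim(H)\), there is a minimal homeomorphism~\(\sigma\) of
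  an infinite compact metrisable space~\(Y\) with
  \[
    \mdim(Y,\sigma)>M,\qquad
    \rc(\Cont(Y)\rtimes_\sigma\Z)\le\rc(H).
  \]
  Consequently,
  \(\frac12\mdim(H)\le\rc(H)\le\rc(\Cst_\ess(H))\).
\end{mainthm}

\begin{mainthm}
  \label{the:PT}
  Let a countably infinite amenable group~\(G\) act freely and
  minimally on a compact metrisable space~\(X\).  If the action has
  the uniform Rokhlin property, then
  \(\rc(\Cont(X)\rtimes G)\ge\frac12\mdim(X,G)\).  If it also has
  dynamical comparison, then
  \[
    \rc(\Cont(X)\rtimes G)=\rc(X\rtimes G)=\tfrac12\mdim(X,G).
  \]
  In particular, this formula holds in the following cases:
  \begin{enumerate}
  \item \(G\) is abelian, for instance, \(G=\Z^d\);
  \item \(G\) is arbitrary, and the action has a free factor on a
    finite-dimensional space.
  \end{enumerate}
\end{mainthm}

The first equality in Theorem~\ref{the:PT} is a stably finite
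counterpart of the pure infiniteness criterion in~\cite{KM}.  The
second one shows that the crossed product remembers the mean
dimension.  It also implies that the crossed product is
\(\mathcal Z\)-stable if and only if the action has the small boundary
property (Corollary~\ref{cor:classifiable}).  For these actions, this
confirms the conjecture for amenable groups in Gardella's
survey~\cite{Gar}.  As an application without a group, we show that
Niu's upper bound~\cite{Niu14} for the radius of comparison of simple
AH~algebras with diagonal maps is an equality
(Corollary~\ref{cor:AH}).

We do not prove~\eqref{eq:PT} in full generality, because our argument
needs Rokhlin towers.  No free minimal action of an amenable group is
known to lack them (see~\cite{Vac}).  Nor do we reprove the integer
case.  It enters exactly once, to deduce the last sentence of
Theorem~\ref{the:transfer} from the construction of~\((Y,\sigma)\).

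Our model is the theorem of Ornstein and Weiss~\cite{OW}, which uses
nested towers to replace a measure-preserving action of an amenable
group by a single transformation.  In topological dynamics, the
pattern of small tiles inside a large tile jumps as the base point
moves.  Cutting the space along these jumps may destroy the mean
dimension.  Instead, we form cones over the bases of the towers and
let a tile shrink to the apex before it changes its place.  Only a
small proportion of the tiles is shrinking at any point.  This
produces an AH~system with diagonal maps that retains almost all the
mean dimension.  Every comparison problem in this system may be posed
in \(\Cont(X)\), solved in \(\Cst_\ess(H)\), and carried back.

Several ingredients are borrowed.  Modelling AH~systems by minimal
homeomorphisms goes back to Giol and Kerr~\cite{GK}.  We use a
Vershik map as in~\cite{HPS}, and we obtain minimality from a sparse
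set of constant coordinates as in~\cite{LW}.  Cuntz subequivalences
are compressed to F\o lner sets in \cite{GK,HP}.

Section~\ref{sec:prelim} contains elementary lemmas about matrices of
continuous functions.  Section~\ref{sec:towers} treats towers in
\'etale groupoids.  In Section~\ref{sec:blocks}, we turn an AH~system
into a minimal homeomorphism and estimate its two invariants.
Section~\ref{sec:transfer} proves Theorem~\ref{the:transfer}, and
Section~\ref{sec:applications} contains the applications.

\section{Preliminaries on Cuntz comparison and width}
\label{sec:prelim}

\subsection{The Cuntz preorder}

Let \(a\) and~\(b\) be positive matrices over a \(\Cst\)-algebra.  We
write \(a\precsim b\) if \(a\) is a limit of elements~\(w^*bw\), and
\(a\sim b\) if \(a\precsim b\precsim a\).  We use the following
standard facts without comment (see~\cite{KR}).  The relation
\(a\precsim b\) holds if and only if \((a-\varepsilon)_+\precsim b\)
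for all \(\varepsilon>0\).  It follows from \(a\le b\).  If
\(\norm{a-b}\le\varepsilon\), then \((a-\varepsilon)_+\precsim b\).
And \(a+b\precsim a\oplus b\).

The \emph{radius of comparison} \(\rc(B)\in[0,\infty]\) of a unital
\(\Cst\)-algebra~\(B\) is the infimum of all \(r>0\) such that
\(a\precsim b\) whenever \(d_\tau(a)+r<d_\tau(b)\) for all normalised
\(2\)-quasitraces~\(\tau\) on~\(B\).  Here
\(d_\tau(a)=\lim\tau(a^{1/n})\).  On exact \(\Cst\)-algebras, these
quasitraces are traces (see~\cite{Haa}).

For a real number \(p\ge0\), let \(1_p\) be the identity matrix of
size~\(\lfloor p\rfloor\).  In this section, \(Z\) denotes a compact
metrisable space.

\begin{lemma}
  \label{lem:few}
  Let \(c_1,\dotsc,c_q\in\Mat_N(\Cont(Z))^+\).  If at most~\(p\) of
  them are non-zero at each point, then
  \(\bigoplus c_j\precsim 1_{Np}\).
\end{lemma}

\begin{proof}
  We may assume that \(p\) is an integer with \(1\le p\le q\).  Let
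  \(f_j(z)\defeq\norm{c_j(z)}^{1/2}\).  Choose
  \(\xi_1,\dotsc,\xi_q\in\C^p\) such that any~\(p\) of them are
  linearly independent.  Let \(w\) be the matrix with
  columns~\(f_j\xi_j\).  Only finitely many Gram matrices occur, so
  there is \(\delta>0\) with \(w^*w\ge\delta\bigoplus f_j^2\).  Hence
  \(\bigoplus f_j^2\precsim1_p\).  Now use \(c_j\le f_j^2 1_N\).
\end{proof}

\subsection{Partial matchings}

\begin{definition}
  A \emph{partial matching} over~\(Z\) is a finite matrix of
  continuous functions \(t_{l,k}\colon Z\to[0,1]\) such that, at each
  point, each row and each column has at most one non-zero entry.  An
  entry is \emph{full} at \(z\in Z\) if its value there is~\(1\).
  Then we also call its row and its column full at~\(z\).
\end{definition}

\begin{lemma}
  \label{lem:match}
  Let \(t\) be a partial matching.  Let
  \(c_l,c'_k\in\Mat_N(\Cont(Z))^+\) satisfy \(c_l(z)=c'_k(z)\)
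  whenever \(t_{l,k}(z)\neq0\).  Assume that, for each~\(z\), at
  most~\(p\) rows~\(l\) with \(c_l(z)\neq0\) fail to be full at~\(z\).
  Then \(\bigoplus c_l\precsim\bigoplus c'_k\oplus1_{Np}\).
\end{lemma}

\begin{proof}
  Let \(w\defeq t\otimes1_N\).  Then
  \[
    \bigoplus_l c_l
    = w\Bigl(\bigoplus_k c'_k\Bigr)w^*
    + \bigoplus_l\Bigl(1-\sum_k t_{l,k}^2\Bigr)c_l .
  \]
  Apply Lemma~\ref{lem:few} to the second summand.
\end{proof}

\begin{lemma}
  \label{lem:allocate}
  Let \(O_1,\dotsc,O_q\subseteq Z\) be open subsets such that each
  point lies in at least~\(p\) of them.
  \begin{enumerate}
  \item \label{en:shrink}%
    There are \(\psi_k\in\Contc(O_k)\) with \(0\le\psi_k\le1\) such
    that at least~\(p\) of them have the value~\(1\) at each point.
  \item \label{en:allocate}%
    Let \(n\) be an integer such that each point lies in at most~\(n\)
    of the sets.  Then there is an \(n\times q\) partial
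    matching~\(t\) with \(t_{l,k}\in\Contc(O_k)\) that has at least
    \(2p-n\) full entries at each point.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Each point has a compact neighbourhood that is contained in at
  least~\(p\) of the sets~\(O_k\).  Cover~\(Z\) by finitely many such
  neighbourhoods, and let \(K_k\) be the union of those contained
  in~\(O_k\).  Urysohn's Lemma now gives~\ref{en:shrink}.

  For~\ref{en:allocate}, we first find open sets \(U_{l,k}\) for
  \(1\le l\le n\) that cover~\(K_k\) for fixed~\(k\) and are disjoint
  for fixed~\(l\).  A decomposition of this kind is also used
  in~\cite{KMP}.  We argue by induction on~\(n\), the case \(n=0\)
  being trivial.  The compact sets \(\bigcap_{k\in J}K_k\) with
  \(\abs J=n\) are disjoint.  Let \(Z_k\) be the union of those with
  \(\min J=k\).  Choose disjoint open sets \(U_{n,k}\supseteq Z_k\).
  Each point lies in at most \(n-1\) of the compact sets
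  \(K_k\setminus U_{n,k}\), so the induction hypothesis applies to
  them.

  Choose non-negative \(f_{l,k}\in\Contc(U_{l,k}\cap O_k)\) with
  \(\sum_l f_{l,k}\le1\) and with equality on~\(K_k\).  Then
  \(t_{l,k}\defeq(2f_{l,k}-1)_+\) is a partial matching.  Suppose that
  \(z\in K_k\) for exactly \(p'\ge p\) columns~\(k\), and that~\(e\) of
  these are full at~\(z\).  In each of the other \(p'-e\) columns, the
  matrix~\(f(z)\) has at least two non-zero entries.  It has at
  most~\(n\) non-zero entries altogether.  So \(e+2(p'-e)\le n\),
  which gives \(e\ge2p-n\).
\end{proof}

\subsection{Width}

Let \(\Lambda\) be a finite family of continuous maps from~\(Z\) to a
metric space, and let \(\alpha>0\).  We define
\(\Widim_\alpha(\Lambda)\) as the least dimension of a compact
polyhedron~\(Q\) with a continuous map \(f\colon Z\to Q\) such that
\[
  f(z)=f(z')\quad\Longrightarrow\quad
  \operatorname{dist}(\lambda(z),\lambda(z'))<\alpha
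  \text{ for all }\lambda\in\Lambda .
\]
We call such a map~\(f\) a \emph{witness}.  Products of witnesses show
that \(\Widim_\alpha\) is subadditive for unions of families.

\begin{lemma}
  \label{lem:limit}
  Let \(Z=\varprojlim Z_m\) for a sequence of compact metrisable
  spaces.  Let \(\Lambda\) be a finite family of maps on~\(Z_0\), with
  pull-backs \(\Lambda_m\) on~\(Z_m\) and \(\Lambda_\infty\) on~\(Z\).
  Then \(\Widim_\alpha(\Lambda_m)\le\Widim_\alpha(\Lambda_\infty)\) for
  all sufficiently large~\(m\).
\end{lemma}

\begin{proof}
  Let \(f\colon Z\to Q\subseteq\R^D\) be a witness of least dimension.
  By compactness, all maps to~\(Q\) near~\(f\) are witnesses as well.
  By the Stone--Weierstra\ss{} Theorem, we may approximate~\(f\) by the
  pull-back of a map \(Z_m\to\R^D\).  After increasing~\(m\), this map
  has values in a neighbourhood that retracts onto~\(Q\).  So we get
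  compatible maps \(f_m\colon Z_m\to Q\) for large~\(m\) whose
  pull-back to~\(Z\) is a witness.  The pairs in~\(Z_m^2\) that violate
  the witness condition for~\(f_m\) form compact sets with empty
  projective limit.  Hence these sets are eventually empty.
\end{proof}

We write \(\Cone(Z)\defeq Z\times[0,1]/Z\times\{0\}\) and denote its
points by \([z,s]\).  We call \(s\) the \emph{height} of this point
and identify \(z\in Z\) with \([z,1]\).

\section{Towers in \'etale groupoids}
\label{sec:towers}

From now on, \(H\) is a second countable \'etale groupoid with range
and source maps \(\rg,\s\) and with compact Hausdorff unit space~\(X\).
We fix a metric on \(\Cone(X)\) and restrict it to~\(X\).  Bisections
are open.  All invariant measures are Borel probability measures
on~\(X\).

\subsection{The radius of comparison of a groupoid}

The algebra \(\Cst_\ess(H)\) is the quotient of \(\Cst_\red(H)\) by
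the singular ideal, which vanishes if \(H\) is Hausdorff.  The span of
the spaces \(\Contc(U)\) for bisections~\(U\) has dense image in it.  A
point \(x\in X\) is \emph{dangerous} if some net in~\(H\) has two
different limits with source~\(x\).  The set of dangerous points is
invariant.  It is meagre, and singular elements vanish on all arrows
whose source is not dangerous (see \cite[Lemma~7.15 and
Proposition~7.18]{KM}).  So the regular representation~\(\pi_x\) on
\(\ell^2(\s^{-1}(x))\) descends to \(\Cst_\ess(H)\) for a dense set of
\(x\in X\).  We need nothing else about the essential norm.

\begin{definition}
  Let \(\rc(H)\) be the infimum of all \(r>0\) with the following
  property: if \(a,b\) are positive matrices over \(\Cont(X)\) with
  \[
    \int_X\rank a(x)\,\mathrm d\mu(x)+r
    <\int_X\rank b(x)\,\mathrm d\mu(x)
  \]
  for all invariant measures~\(\mu\), then \(a\precsim b\) over
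  \(\Cst_\ess(H)\).
\end{definition}

A normalised \(2\)-quasitrace~\(\tau\) on \(\Cst_\ess(H)\) restricts
to a trace on matrices over \(\Cont(X)\).  The corresponding
measure~\(\mu\) is invariant because \(\tau(f^*f)=\tau(ff^*)\) for~\(f\)
supported in a bisection.  And
\(d_\tau(a)=\int\rank a\,\mathrm d\mu\).  Therefore,
\begin{equation}
  \label{eq:relative}
  \rc(H)\le\rc(\Cst_\ess(H)).
\end{equation}

\subsection{F\o lner families and mean dimension}

Call \(K\subseteq H\) \emph{bounded} if it is a finite union of
compact subsets of bisections.  A finite, non-empty subset~\(F\) of a
source fibre is \emph{\((K,\eta)\)-F\o lner} if \(K\gamma\subseteq F\)
holds for all but at most \(\eta\abs F\) elements \(\gamma\in F\).

\begin{definition}
  A \emph{family} \(T=(P,u)\) of size~\(h\) consists of a compact
  metrisable space~\(P\) and continuous maps
  \(u_1,\dotsc,u_h\colon P\to H\) such that, for each \(x\in P\), the
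  arrows \(u_k(x)\) are distinct and have the same source.  We write
  \[
    F_T(x)\defeq\{u_1(x),\dotsc,u_h(x)\},\qquad
    x_k\defeq\rg(u_k(x)).
  \]
  The family is \((K,\eta)\)-F\o lner if all the sets \(F_T(x)\) are.
  It is a \emph{tower} with base~\(V\) if \(P=\overline V\) for a
  non-empty open subset \(V\subseteq X\), \(\s(u_k(x))=x\) for all
  \(k,x\), and the map \((k,x)\mapsto x_k\) is injective.  A tower
  \emph{covers up to~\(\eta\)} if \(h\mu(V)>1-\eta\) for all invariant
  measures~\(\mu\).
\end{definition}

\begin{definition}
  \label{def:URP}
  The groupoid~\(H\) has the \emph{uniform Rokhlin property} if, for
  all bounded~\(K\) and all \(\eta>0\), there is a
  \((K,\eta)\)-F\o lner tower of size greater than~\(1/\eta\) that
  covers up to~\(\eta\).
\end{definition}

For group actions, this follows from Niu's property of the same name
(see Lemma~\ref{lem:group_URP}).  For a family~\(T\), let
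\(\Widim_\alpha(T)\) be the width of the maps \(x\mapsto x_k\),
\(1\le k\le h\).  Define
\[
  \mdim_\alpha(H)\defeq
  \inf_{K,\eta}\ \sup_T\ \frac{\Widim_\alpha(T)}{h},\qquad
  \mdim(H)\defeq\sup_{\alpha>0}\mdim_\alpha(H),
\]
where \(T\) runs through the \((K,\eta)\)-F\o lner families and \(h\)
is the size of~\(T\).  For an action of an amenable group~\(G\), each
F\o lner set in~\(G\) gives a family with \(P=X\).  Conversely, any
family splits into finitely many clopen pieces on which the group
elements involved are constant.  Hence \(\mdim(X\rtimes G)\) is the
usual mean dimension \(\mdim(X,G)\).

\subsection{Tiling by a tower}

Let \(T=(\overline V,u)\) be a tower of size~\(h\), and let
\(T'=(P',u')\) be a family of size~\(h'\).  For \(k\le h'\) and a map
\(\iota\colon\{1,\dotsc,h\}\to\{1,\dotsc,h'\}\), let
\begin{equation}
  \label{eq:O}
  O_{k,\iota}\defeq
  \{x\in P' : x_k\in V,\ u_j(x_k)u'_k(x)=u'_{\iota(j)}(x)
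  \text{ for all }j\},\qquad
  O_k\defeq\bigsqcup_\iota O_{k,\iota}.
\end{equation}
These sets are open because \(\s\) is a local homeomorphism.  If
\(x_k\in V\), then we call \(F_T(x_k)u'_k(x)\) a \emph{tile}.  So
\(x\in O_k\) means that this tile is contained in \(F_{T'}(x)\).  Tiles
for different~\(k\) are disjoint.  Indeed, if
\(u_j(x_k)u'_k(x)=u_i(x_l)u'_l(x)\), then comparing ranges gives
\(j=i\) and \(x_k=x_l\), and then cancellation gives \(k=l\).

\begin{lemma}
  \label{lem:tiling}
  Let \(T\) cover up to~\(\eta\) and let \(\delta>0\).  If \(T'\) is
  sufficiently F\o lner, then all \(x\in P'\) satisfy
  \[
    (1-2\eta)\frac{h'}h\le\abs{\{k:x\in O_k\}}\le\frac{h'}h,\qquad
    \abs{\{k:x_k\in V\}}\le(1+\delta)\frac{h'}h .
  \]
\end{lemma}

\begin{proof}
  For a net of increasingly F\o lner sets~\(F\), any weak limit point
  of the measures \(\abs F^{-1}\sum_{\gamma\in F}\delta_{\rg(\gamma)}\)
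  is invariant.  Since \(V\) is open, it follows that \(x_k\in V\) for
  more than \((1-\eta)h'/h\) indices~\(k\) once \(T'\) is sufficiently
  F\o lner.  The set \(\bigcup_j u_j(\overline V)\) is bounded.  So we
  may also arrange that at most \(\min\{\eta,\delta\}h'/h\) of the
  tiles are not contained in \(F_{T'}(x)\).  At most \(h'/h\) tiles are
  contained in it because they are disjoint.
\end{proof}

Given \(\alpha>0\), fix \(e=e(\alpha)\) and a continuous map
\(\theta\colon X\to[0,1]^e\) whose fibres have diameter less
than~\(\alpha\).  A sufficiently fine partition of unity gives such a
map.

\begin{lemma}
  \label{lem:tower_bound}
  If a tower~\(T\) of size~\(h\) covers up to~\(\eta\), then
  \[
    \mdim_\alpha(H)\le\frac{\Widim_\alpha(T)+1}{h}+2e\eta .
  \]
\end{lemma}

\begin{proof}
  Let \(f\colon\overline V\to Q\) be a witness of least dimension.  Let
  \(T'\) be as in Lemma~\ref{lem:tiling}.
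  Lemma~\ref{lem:allocate}.\ref{en:shrink} gives
  \(\psi_k\in\Contc(O_k)\), of which at least \((1-2\eta)h'/h\)
  equal~\(1\) at each point.  Let \(\psi_{k,\iota}\) be the part
  of~\(\psi_k\) on \(O_{k,\iota}\).  Let \(\beta_i\) be the sum of all
  \(\psi_{k,\iota}\) with \(i\) in the image of~\(\iota\).  At each
  point, at most one term in this sum is non-zero, and \(\beta_i=1\) for
  all but \(2\eta h'\) indices~\(i\).  Consider the continuous map
  \[
    x\mapsto
    \Bigl(\bigl([f(x_k),\psi_{k,\iota}(x)]\bigr)_{k,\iota},\
    \bigl((1-\beta_i(x))\theta(x_i)\bigr)_i\Bigr)
  \]
  on~\(P'\).  Coordinates of the first kind lie in \(\Cone(Q)\), and
  they are defined to be the apex outside \(O_{k,\iota}\).  At most
  \(h'/h\) of them differ from the apex.  So the map has values in a
  polyhedron of dimension at most \((\dim Q+1)h'/h+2e\eta h'\).

  Let \(x\) and~\(y\) have the same image.  Then the functions
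  \(\psi_{k,\iota}\) and~\(\beta_i\) agree at \(x\) and~\(y\).  If
  \(\beta_i(x)<1\), then \(\theta(x_i)=\theta(y_i)\).  Otherwise, there
  are \(k,\iota,j\) with \(x,y\in O_{k,\iota}\), \(i=\iota(j)\) and
  \(f(x_k)=f(y_k)\).  Then \(x_i=\rg(u_j(x_k))\) and
  \(y_i=\rg(u_j(y_k))\).  In both cases, \(x_i\) and~\(y_i\) are at
  distance less than~\(\alpha\).  So our map is a witness for~\(T'\).
\end{proof}

\subsection{Compression to a tower}

For a tower~\(T\) of size~\(h\) and a matrix~\(a\) over \(\Cont(X)\),
define a matrix over \(\Cont(\overline V)\) by
\(a_T(x)\defeq\bigoplus_{k=1}^h a(x_k)\).

\begin{lemma}
  \label{lem:compress}
  Let \(a,b\in\Mat_N(\Cont(X))^+\) satisfy \(a\precsim b\) over
  \(\Cst_\ess(H)\), and let \(\varepsilon,\eta>0\).  For all
  sufficiently F\o lner towers~\(T\),
  \[
    (a_T-\varepsilon)_+\precsim b_T\oplus1_{\eta h}
    \qquad\text{over }\Cont(\overline V).
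  \]
\end{lemma}

\begin{proof}
  There are finitely many bisections~\(U_i\) and
  \(v_i\in\Mat_N(\Contc(U_i))\) such that \(v\defeq\sum v_i\) satisfies
  \(\norm{v^*bv-a}<\varepsilon\) in the essential norm.  Let \(K\) be
  the union of the compact supports \(\supp v_i\subseteq U_i\).  Let
  \(T\) be \((K,\eta/N)\)-F\o lner, and put
  \[
    G_l\defeq\{x\in\overline V: Ku_l(x)\subseteq F_T(x)\}.
  \]
  Let \(x\in G_l\) and fix~\(i\).  Either
  \(x_l\notin\s(\supp v_i)\), or \(U_iu_l(x)=\{u_k(x)\}\) for
  some~\(k\).  Both conditions persist near~\(x\).  Hence \(G_l\) is
  open, and the functions \(x\mapsto v(u_k(x)u_l(x)^{-1})\) are
  continuous on~\(G_l\), even if \(H\) is not Hausdorff.

  By Lemma~\ref{lem:allocate}.\ref{en:shrink}, there are
  \(\psi_l\in\Contc(G_l)\) with values in \([0,1]\) of which all but
  \(\eta h/N\) equal~\(1\) at each point.  The matrix
  \[
    w_{k,l}(x)\defeq v(u_k(x)u_l(x)^{-1})\psi_l(x)
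  \]
  is continuous on~\(\overline V\).  If \(\psi_l(x)\neq0\), then the
  column of \(\pi_x(v)\) at \(u_l(x)\) is supported in \(F_T(x)\).  So
  \[
    \norm[\Big]{w(x)^*b_T(x)w(x)-\bigoplus_l\psi_l(x)^2a(x_l)}
    \le\norm{\pi_x(v^*bv-a)}.
  \]
  The right side is less than~\(\varepsilon\) on a dense subset
  of~\(V\).  Hence the left side is at most~\(\varepsilon\)
  on~\(\overline V\).  Thus \(a_T\) is within~\(\varepsilon\) of
  \(w^*b_Tw+\bigoplus_l(1-\psi_l(x)^2)a(x_l)\).  Lemma~\ref{lem:few}
  bounds the last term by~\(1_{\eta h}\).
\end{proof}

\section{Minimal homeomorphisms from block systems}
\label{sec:blocks}

\begin{definition}
  \label{def:block}
  A \emph{block system} consists of compact metric spaces~\(W_n\) with
  base points~\(o_n\), integers \(q_n\ge2\), and \(1\)-Lipschitz maps
  \(\lambda_{n,1},\dotsc,\lambda_{n,q_n}\colon W_{n+1}\to W_n\) for
  \(n\ge0\), such that
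  \begin{enumerate}
  \item \label{en:ends}%
    \(\lambda_{n,1}\) and \(\lambda_{n,q_n}\) are constant with
    value~\(o_n\);
  \item \label{en:dense}%
    the values of the constant maps among the \(\lambda_{n,l}\) are
    \(2^{-n}\)-dense in~\(W_n\).
  \end{enumerate}
\end{definition}

Let \(d_0\defeq1\) and \(d_{n+1}\defeq q_nd_n\).  For \(n<m\), let
\(L_{n,m}\) be the set of words \(\ell=(l_n,\dotsc,l_{m-1})\) with
\(1\le l_i\le q_i\).  It has \(d_m/d_n\) elements.  Put
\(\lambda_\ell\defeq\lambda_{n,l_n}\circ\dotsb\circ
\lambda_{m-1,l_{m-1}}\colon W_m\to W_n\).  For a matrix~\(a\) over
\(\Cont(W_n)\), let
\[
  a^{(m)}\defeq\bigoplus_{\ell\in L_{n,m}}a\circ\lambda_\ell .
\]

Let \(Y\) be the projective limit of the spaces
\(W_n\times\{0,\dotsc,d_n-1\}\) for the maps
\[
  (w,(l-1)d_n+j)\mapsto(\lambda_{n,l}(w),j),\qquad
  w\in W_{n+1},\quad 1\le l\le q_n,\quad 0\le j<d_n .
\]
We write \(w_n\) and~\(j_n\) for the coordinate functions on~\(Y\).
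By~\ref{en:ends}, there is exactly one point~\(y^-\) with
\(j_n=d_n-1\) for all~\(n\), and exactly one point~\(y^+\) with
\(j_n=0\) for all~\(n\).  If \(y\neq y^-\), then \(j_n(y)<d_n-1\) for
all large~\(n\).  Let \(\sigma(y)\) be the point with coordinates
\((w_n(y),j_n(y)+1)\) for these~\(n\).  This defines a homeomorphism
\(Y\setminus\{y^-\}\to Y\setminus\{y^+\}\).  Since \(Y\) is compact,
putting \(\sigma(y^-)\defeq y^+\) gives a homeomorphism of~\(Y\).  It
adds~\(1\) to~\(j_n\) modulo~\(d_n\), so all its orbits are infinite.

The homeomorphism~\(\sigma\) is minimal.  Indeed, \(j_{n+1}\) takes all
possible values along each orbit.  So \((w_n,j_n)\) takes all values
\((c,j)\), where \(c\) is the value of a constant map~\(\lambda_{n,l}\)
and \(j\) is arbitrary.  By~\ref{en:dense} and the Lipschitz
condition, each orbit comes within~\(2^{-n}\) of any given point in all
coordinates up to the \(n\)th one.

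\begin{lemma}
  \label{lem:block_width}
  Let \(M>\mdim(Y,\sigma)\) and \(\alpha>0\).  For all sufficiently
  large~\(m\),
  \[
    \Widim_\alpha\bigl((\lambda_\ell)_{\ell\in L_{0,m}}\bigr)\le Md_m .
  \]
\end{lemma}

\begin{proof}
  For large~\(n\), the maps \(w_0\circ\sigma^j\) with \(0\le j<d_n\)
  have width at most~\(Md_n\).  On the subset \(\{j_n=0\}\), they are
  the maps \(\lambda_\ell\circ w_n\) with \(\ell\in L_{0,n}\).  This
  subset is the projective limit of the spaces \(W_m\times L_{n,m}\).
  So Lemma~\ref{lem:limit} shows that, for large~\(m\) and each
  \(\ell'\in L_{n,m}\), the family
  \((\lambda_\ell\circ\lambda_{\ell'})_{\ell\in L_{0,n}}\) has width at
  most~\(Md_n\).  Now sum over~\(\ell'\).
\end{proof}

\begin{proposition}
  \label{pro:block_rc}
  Let \(r>0\) and assume the following.
  \begin{itemize}
  \item[\((*)\)] If \(a,b\) are positive matrices over some
    \(\Cont(W_n)\) with \(\rank a+rd_n\le\rank b\) everywhere, and
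    \(\varepsilon,\eta>0\), then
    \((a^{(m)}-\varepsilon)_+\precsim b^{(m)}\oplus1_{\eta d_m}\) for
    some \(m>n\).
  \end{itemize}
  Then \(\rc(\Cont(Y)\rtimes_\sigma\Z)\le r\).
\end{proposition}

\begin{proof}
  Let \(u\) be the unitary with \(ufu^*=f\circ\sigma^{-1}\).  The maps
  \[
    \Mat_{d_n}(\Cont(W_n))\to\Cont(Y)\rtimes_\sigma\Z,\qquad
    f\otimes e_{i,j}\mapsto(f\circ w_n)\,\chi_{\{j_n=i\}}\,u^{i-j},
  \]
  are unital homomorphisms compatible with \(a\mapsto a^{(n+1)}\).  By
  compactness, the image of~\(a\) has norm \(\lim_m\norm{a^{(m)}}\).
  So \(A\defeq\varinjlim\Mat_{d_n}(\Cont(W_n))\) embeds into the
  crossed product.  Its image is generated by \(\Cont(Y)\) and
  \(\Cont_0(Y\setminus\{y^+\})u\).  This is Putnam's orbit-breaking
  subalgebra at the point~\(y^+\).  For a minimal homeomorphism of an
  infinite compact metrisable space, such a subalgebra is large and
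  hence has the same radius of comparison as the crossed product (see
  \cite[Theorems 7.10 and~6.14]{Phi}).  It remains to prove
  \(\rc(A)\le r\).

  Let \(r'>r\).  Let \(a,b\) be positive matrices over~\(A\) with
  \(d_\tau(a)+r'<d_\tau(b)\) for all tracial states~\(\tau\).  Let
  \(\varepsilon>0\).  Let \(g_\delta\) be the function that is~\(0\) on
  \([0,\delta]\), \(1\) on \([2\delta,\infty)\), and affine in between.
  Since the trace space is compact, there is \(\delta>0\) with
  \[
    \tau(g_\varepsilon(a))+r'<\tau(g_\delta(b))
    \qquad\text{for all }\tau.
  \]
  Choose positive matrices \(a',b'\) at some stage~\(n\) that satisfy
  the same inequality, with \(\norm{a-a'}<\varepsilon\) and
  \(\norm{b-b'}<\delta\).  After increasing~\(n\), the inequality holds
  for all tracial states of the \(n\)th stage.  Otherwise, a limit of
  offending traces would violate it on~\(A\).  So
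  \(a''\defeq(a'-2\varepsilon)_+\) and \(b''\defeq(b'-\delta)_+\),
  viewed as matrices over \(\Cont(W_n)\), satisfy
  \[
    \rank a''+r'd_n\le\rank b'',\qquad
    (a-3\varepsilon)_+\precsim a'',\qquad b''\precsim b .
  \]
  Increase~\(n\) at least once more, so that \((r'-r)d_n\ge1\).  Then
  \(b''\) has a non-zero constant direct summand.  Hence
  \(b''\sim c\oplus1_1\) over \(\Cont(W_n)\) for some~\(c\) with
  \(\rank a''+rd_n\le\rank c\).  Now \((*)\) with \(\eta=1/d_n\) gives
  \((a''-\varepsilon')_+\precsim b''\) over~\(A\) for all
  \(\varepsilon'>0\).  So \((a-3\varepsilon)_+\precsim b\).  Since
  \(\varepsilon\) is arbitrary, \(a\precsim b\).
\end{proof}

\section{The transfer theorem}
\label{sec:transfer}

In this section, \(H\) has the uniform Rokhlin property.  Choose
numbers \(\eta_n>0\) for \(n\ge0\), and let
\(\delta_n\defeq\sum_{i\ge n}\eta_i\).  We assume \(\delta_0\le1/10\).

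\subsection{The block system of a sequence of towers}

We construct towers \(T_n\) with bases~\(V_n\) and sizes~\(h_n\) such
that \(T_n\) covers up to~\(\eta_n\).  We put
\[
  P_n\defeq\overline{V_n},\qquad
  W_n\defeq\Cone(P_n),\qquad
  \kappa_n\defeq h_{n+1}/h_n,
\]
and let \(o_n\) be the apex of~\(W_n\).  The tower~\(T_0\) has
base~\(X\) and size~\(1\), and it consists of the unit arrows.

Suppose that \(T_n\) and a metric on~\(W_n\) are given.  Choose a
finite \(2^{-n}\)-dense subset \(E_n\subseteq W_n\).  Choose
\(T_{n+1}\) so that the first estimate in Lemma~\ref{lem:tiling} holds
for \((T,T')=(T_n,T_{n+1})\) and
\begin{equation}
  \label{eq:tall}
  \eta_n\kappa_n\ge\abs{E_n}+2 .
\end{equation}
There is a cofinal sequence of bounded sets because \(H\) is second
countable.  So we may also arrange that, for any \(K\) and~\(\eta\), the
towers~\(T_n\) are eventually \((K,\eta)\)-F\o lner.

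Apply Lemma~\ref{lem:allocate}.\ref{en:allocate} to the sets
\(O_k\subseteq P_{n+1}\) in~\eqref{eq:O}.  This gives a partial
matching~\(t\) with \(\lfloor\kappa_n\rfloor\) rows, with
\(t_{l,k}\in\Contc(O_k)\), and with at least \((1-4\eta_n)\kappa_n\)
full entries at each point.  Let \(C_n\subseteq V_n\) be the compact
set of all~\(x_k\) with \(x\in\supp t_{l,k}\) for some \(l,k\).  Choose
continuous functions \(\zeta_l\colon[0,1]\to[0,1]\), one for each row,
with \(\zeta_l(0)=0\) and \(\zeta_l(1)=1\), such that at most one of
them lies strictly between \(0\) and~\(1\) at any point.  For each
row~\(l\), define a map
\begin{equation}
  \label{eq:eigenvalue}
  W_{n+1}\to W_n,\qquad
  [x,s]\mapsto
  \begin{cases}
    \bigl[x_k,\ \zeta_l(s)\min\{1,2t_{l,k}(x)\}\bigr]
    &\text{if }t_{l,k}(x)\neq0,\\
    o_n&\text{if there is no such }k.
  \end{cases}
\end{equation}
The height of the image is a continuous function that vanishes for
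\(s=0\).  Where it is positive, \(k\) is locally constant.  Hence the
map is well defined and continuous.

Add the constant maps with values in~\(E_n\).  Put two more constant
maps with value~\(o_n\) at the beginning and the end of the list.  This
defines \(\lambda_{n,1},\dotsc,\lambda_{n,q_n}\).  Finally, choose a
metric on~\(W_{n+1}\) for which these finitely many maps are
\(1\)-Lipschitz.  The result is a block system.  Let \((Y,\sigma)\) be
its minimal homeomorphism.

By~\eqref{eq:tall}, \(\kappa_n\le q_n\le(1+\eta_n)\kappa_n\).  Hence
\begin{equation}
  \label{eq:sizes}
  \frac{h_m}{h_n}\le\frac{d_m}{d_n}\le(1+2\delta_n)\frac{h_m}{h_n}
  \qquad\text{for }n<m .
\end{equation}

The next two lemmas describe the block system.  The first one says
that few tiles are shrinking at any point.  The second one says that a
block over a point of~\(P_m\) lists almost all smaller tiles exactly
once.

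\begin{lemma}
  \label{lem:few_shrinking}
  For each \(w\in W_{n+1}\), at most \(6\eta_nq_n\) of the points
  \(\lambda_{n,l}(w)\) lie outside \(P_n\cup\{o_n\}\).
\end{lemma}

\begin{proof}
  Let \(w=[x,s]\).  All but at most
  \(q_n-(1-4\eta_n)\kappa_n\le5\eta_n\kappa_n\) of the maps come from
  rows that are full at~\(x\).  For such a row~\(l\), the image has
  height \(\zeta_l(s)\).  This is \(0\) or~\(1\), with at most one
  exception.  And \(1\le\eta_n\kappa_n\).
\end{proof}

\begin{lemma}
  \label{lem:nested}
  For \(n<m\), there is a partial matching \(\tau^{n,m}\) over~\(P_m\)
  with rows \(\ell\in L_{n,m}\) and columns \(k=1,\dotsc,h_m\) such
  that
  \begin{enumerate}
  \item \label{en:nested_many}%
    at each point, at least \((1-4\delta_n)h_m/h_n\) entries are full;
  \item \label{en:nested_value}%
    if \(\tau^{n,m}_{\ell,k}(x)\neq0\), then \(x_k\in C_n\) and
    \(\lambda_\ell(x)=x_k\) in \(P_n\subseteq W_n\).
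  \end{enumerate}
\end{lemma}

\begin{proof}
  For \(m=n+1\), take the matrix \((2t_{l,k}-1)_+\) and add zero rows
  for the constant maps that were added to the list.
  Then~\ref{en:nested_value} follows from~\eqref{eq:eigenvalue}.
  Recursively, define
  \[
    \tau^{n,m+1}_{(\ell,l),i}(x)\defeq
    \sum\tau^{m,m+1}_{l,k}(x)\,\tau^{n,m}_{\ell,j}(x_k).
  \]
  The sum runs over all \(k,\iota,j\) with \(x\in O_{k,\iota}\) and
  \(\iota(j)=i\), where \(O_{k,\iota}\) refers to \((T_m,T_{m+1})\).
  This function is continuous because \(\tau^{m,m+1}_{l,k}\) has compact
  support in the disjoint union of the open sets~\(O_{k,\iota}\).

  Consider the non-zero terms at a point~\(x\).  The row \((\ell,l)\)
  determines~\(k\), then \(\iota\) and~\(j\), and so~\(i\).  Conversely,
  \(i\) determines \(k\) and~\(j\) because the tiles are disjoint, and
  these determine \(l\) and~\(\ell\).  So we get a partial matching.  For
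  a non-zero term,
  \(\lambda_{(\ell,l)}(x)=\lambda_\ell(x_k)=(x_k)_j=x_i\), and this
  point lies in~\(C_n\).  This proves~\ref{en:nested_value}.  By
  induction, \(\tau^{n,m}\) has at least
  \(\prod_{i=n}^{m-1}(1-4\eta_i)\kappa_i\) full entries.  This
  implies~\ref{en:nested_many}.
\end{proof}

\subsection{The radius of comparison does not increase}

\begin{proposition}
  \label{pro:transfer_rc}
  \(\rc(\Cont(Y)\rtimes_\sigma\Z)\le\rc(H)\).
\end{proposition}

\begin{proof}
  Let \(r>\rc(H)\).  We verify condition~\((*)\) in
  Proposition~\ref{pro:block_rc}.  Let
  \(a,b\in\Mat_N(\Cont(W_n))^+\) satisfy \(\rank a+rd_n\le\rank b\), and
  let \(\varepsilon,\eta>0\).  Moving \(a\) and~\(b\) to a later stage
  preserves this inequality and the ratio \(\nu\defeq N/d_n\).  So we may
  assume that
  \[
    r(1-\eta_n)>\rc(H),\qquad 18\nu\delta_n\le\eta .
  \]

  First we pose the problem in \(\Cont(X)\).  Choose a strictly positive
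  \(\varphi\in\Cont_0(V_n)\) with \(\varphi=1\) on~\(C_n\).  Let
  \(\tilde a\defeq\varphi\cdot a|_{V_n}\) and
  \(\tilde b\defeq\varphi\cdot b|_{V_n}\), extended by zero to~\(X\).
  Since \(d_n\ge h_n\), every invariant measure~\(\mu\) satisfies
  \[
    \int_X(\rank\tilde b-\rank\tilde a)\,\mathrm d\mu
    \ge rd_n\mu(V_n)>r(1-\eta_n).
  \]
  Hence \(\tilde a\precsim\tilde b\) over \(\Cst_\ess(H)\).  By
  Lemma~\ref{lem:compress}, all large~\(m\) satisfy
  \begin{equation}
    \label{eq:middle}
    (\tilde a_{T_m}-\varepsilon)_+
    \precsim\tilde b_{T_m}\oplus1_{\nu\delta_nd_m}
    \qquad\text{over }\Cont(P_m).
  \end{equation}
  Fix such an \(m>n\).  By Lemma~\ref{lem:tiling}, we may also assume
  that, for each \(x\in P_m\), at most \((1+\delta_n)h_m/h_n\) of the
  points~\(x_k\) lie in~\(V_n\).

  Next we carry this back to the block system over~\(P_m\).  Let
  \(c\defeq(a-\varepsilon)_+\).  If \(\tau^{n,m}_{\ell,k}(x)\neq0\), then
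  Lemma~\ref{lem:nested}.\ref{en:nested_value} gives
  \[
    c(\lambda_\ell(x))=(\tilde a(x_k)-\varepsilon)_+,\qquad
    b(\lambda_\ell(x))=\tilde b(x_k).
  \]
  By~\eqref{eq:sizes} and
  Lemma~\ref{lem:nested}.\ref{en:nested_many}, at most
  \(6\delta_nh_m/h_n\) rows of \(\tau^{n,m}\) fail to be full at~\(x\).
  And at most \(5\delta_nh_m/h_n\) columns~\(k\) with \(x_k\in V_n\) fail
  to be full.  We apply Lemma~\ref{lem:match} to \(\tau^{n,m}\) and to
  its transpose.  Since \(Nh_m/h_n\le\nu d_m\), this gives
  \[
    c^{(m)}|_{P_m}\precsim
    (\tilde a_{T_m}-\varepsilon)_+\oplus1_{6\nu\delta_nd_m},\qquad
    \tilde b_{T_m}\precsim b^{(m)}|_{P_m}\oplus1_{5\nu\delta_nd_m}.
  \]
  Let \(b'\defeq b^{(m)}\oplus1_{12\nu\delta_nd_m}\).  Together
  with~\eqref{eq:middle}, we get \(c^{(m)}\precsim b'\) over~\(P_m\).
  The same relation holds at the single point~\(o_m\) by the rank
  inequality.  So it holds over the closed subset
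  \(P_m\sqcup\{o_m\}\) of~\(W_m\).

  Finally, we deal with the rest of the cone.  By Tietze's Theorem,
  there is a matrix~\(w\) over \(\Cont(W_m)\) with
  \(\norm{c^{(m)}-w^*b'w}<\varepsilon\) on an open neighbourhood~\(O\) of
  \(P_m\cup\{o_m\}\).  Choose \(\psi\in\Contc(O)\) with \(0\le\psi\le1\)
  and \(\psi=1\) on \(P_m\cup\{o_m\}\).  Then \(c^{(m)}\) is
  within~\(\varepsilon\) of \(\psi w^*b'w+(1-\psi)c^{(m)}\).  Thus
  \[
    (c^{(m)}-\varepsilon)_+\precsim b'\oplus(1-\psi)c^{(m)}
    \qquad\text{over }\Cont(W_m).
  \]
  The last summand has size~\(\nu d_m\) and vanishes on
  \(P_m\cup\{o_m\}\).  By Lemmas \ref{lem:few_shrinking}
  and~\ref{lem:few}, its image at stage \(m+1\) is dominated by
  \(1_{6\nu\eta_md_{m+1}}\).  Since \(\eta_m\le\delta_n\), we conclude
  that
  \[
    (a^{(m+1)}-2\varepsilon)_+
    \precsim b^{(m+1)}\oplus1_{18\nu\delta_nd_{m+1}}
    \precsim b^{(m+1)}\oplus1_{\eta d_{m+1}} .
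  \]
  As \(\varepsilon\) is arbitrary, this proves~\((*)\).
\end{proof}

\subsection{The mean dimension almost survives}

\begin{proposition}
  \label{pro:transfer_mdim}
  For \(\alpha>0\) and \(e=e(\alpha)\) as in
  Lemma~\textup{\ref{lem:tower_bound}},
  \[
    \mdim_\alpha(H)\le(1+2\delta_0)\mdim(Y,\sigma)+(6e+4)\delta_0 .
  \]
\end{proposition}

\begin{proof}
  Let \(M>\mdim(Y,\sigma)\).  For large~\(m\),
  Lemma~\ref{lem:block_width} gives a witness \(f\colon W_m\to Q\) for
  the family \((\lambda_\ell)_{\ell\in L_{0,m}}\) with
  \(\dim Q\le Md_m\le M(1+2\delta_0)h_m\).  Let
  \(\tau\defeq\tau^{0,m}\) and \(\beta_k\defeq\sum_\ell\tau_{\ell,k}\).
  Define a map on~\(P_m\) by
  \[
    \Phi(x)\defeq\Bigl(f(x),\ \tau(x),\
    \bigl((1-\beta_k(x))\theta(x_k)\bigr)_{k\le h_m}\Bigr).
  \]
  At each point, at most \(4\delta_0h_m\) columns of~\(\tau\) are not
  full.  So the second and third components have values in skeleta of
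  cubes, of dimension at most \(4\delta_0h_m\) and \(4e\delta_0h_m\).

  Let \(\Phi(x)=\Phi(y)\) and \(k\le h_m\).  If \(\tau_{\ell,k}(x)=1\) for
  some~\(\ell\), then also \(\tau_{\ell,k}(y)=1\).  Hence
  \(x_k=\lambda_\ell(x)\) and \(y_k=\lambda_\ell(y)\), and these points
  are at distance less than~\(\alpha\) because \(f(x)=f(y)\).  Otherwise,
  \(\beta_k(x)=\beta_k(y)<1\).  Then \(\theta(x_k)=\theta(y_k)\), with
  the same conclusion.  So \(\Phi\) is a witness for~\(T_m\).  Now
  Lemma~\ref{lem:tower_bound} gives
  \[
    \mdim_\alpha(H)\le
    M(1+2\delta_0)+4(e+1)\delta_0+h_m^{-1}+2e\eta_m .
  \]
  Let \(m\to\infty\) and \(M\searrow\mdim(Y,\sigma)\).
\end{proof}

The remaining input is the integer case of the conjecture.

\begin{theorem}[\cite{OAI}]
  \label{the:integers}
  If \(\sigma\) is a minimal homeomorphism of an infinite compact
  metrisable space~\(Y\), then
  \(\rc(\Cont(Y)\rtimes_\sigma\Z)=\frac12\mdim(Y,\sigma)\) in
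  \([0,\infty]\).
\end{theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{the:transfer}}]
  Choose \(\alpha\) with \(\mdim_\alpha(H)>M\).  This fixes~\(e\).  Then
  choose the numbers~\(\eta_n\) so small that
  \((1+2\delta_0)M+(6e+4)\delta_0<\mdim_\alpha(H)\).  Propositions
  \ref{pro:transfer_rc} and~\ref{pro:transfer_mdim} show that the
  resulting system \((Y,\sigma)\) has the required properties.
  Theorem~\ref{the:integers} then gives \(M<2\rc(H)\).  Since this holds
  for all \(M<\mdim(H)\), the last statement follows
  from~\eqref{eq:relative}.
\end{proof}

\section{Crossed products and AH algebras}
\label{sec:applications}

\subsection{Actions of amenable groups}

Let a countably infinite amenable group~\(G\) act on a compact
metrisable space~\(X\).  The groupoid \(X\rtimes G\) is Hausdorff, and
its essential \(\Cst\)-algebra is \(\Cont(X)\rtimes G\).

The action has the \emph{uniform Rokhlin property} of~\cite{Niu22} if,
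for all finite \(K\subseteq G\) and \(\eta>0\), there are finitely many
open sets \(B_i\subseteq X\) and \((K,\eta)\)-F\o lner sets
\(S_i\subseteq G\) such that the sets \(gB_i\) for \(g\in S_i\) are all
disjoint and their union has measure greater than \(1-\eta\) for all
invariant measures.  It has \emph{dynamical comparison} if, whenever a
closed set~\(C\) has smaller measure than an open set~\(U\) for all
invariant measures, finitely many open sets covering~\(C\) have disjoint
translates inside~\(U\) (see~\cite{Kerr}).

\begin{lemma}
  \label{lem:group_URP}
  If the action has the uniform Rokhlin property, then \(X\rtimes G\)
  satisfies Definition~\textup{\ref{def:URP}}.
\end{lemma}

\begin{proof}
  We must make all shapes equally large.  Fix \(K\) and~\(\eta\).
  By~\cite{DHZ}, \(G\) is a disjoint union of right translates of
  finitely many \((K,\eta)\)-F\o lner sets \(R_1,\dotsc,R_p\).  Let
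  \(h>1/\eta\) be a common multiple of their cardinalities.  Take
  \((B_i,S_i)\) as above, with \(S_i\) so F\o lner that
  \(ph\le\eta\abs{S_i}\) and that the translates contained in~\(S_i\)
  cover all but \(\eta\abs{S_i}\) of its elements.  The set of invariant
  measures is compact.  So we may shrink the sets~\(B_i\) to make the
  closures of all \(gB_i\) disjoint and still keep the measure estimate.

  Inside each~\(S_i\), bundle translates of the same~\(R_j\) into
  disjoint sets with exactly~\(h\) elements.  These bundles are
  \((K,\eta)\)-F\o lner and leave out at most \(2\eta\abs{S_i}\)
  elements.  For each bundle \(S\subseteq S_i\), pick \(g\in S\).  Let
  \(V\) be the union of the resulting sets~\(gB_i\).  Over
  \(g\overline{B_i}\), let \(u_1,\dotsc,u_h\) be given by the elements
  of~\(Sg^{-1}\).  This is a \((K,\eta)\)-F\o lner tower that covers up
  to~\(3\eta\).
\end{proof}

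\begin{proof}[Proof of Theorem~\textup{\ref{the:PT}}]
  Lemma~\ref{lem:group_URP} and Theorem~\ref{the:transfer} give
  \[
    \tfrac12\mdim(X,G)\le\rc(X\rtimes G)\le\rc(\Cont(X)\rtimes G).
  \]
  Niu~\cite{Niu22} proves
  \(\rc(\Cont(X)\rtimes G)\le\frac12\mdim(X,G)\) for free minimal
  actions with the uniform Rokhlin property and Cuntz comparison of
  open sets.  The latter property follows from dynamical comparison.
  This gives the two equalities.

  Free minimal actions of abelian groups have both the uniform Rokhlin
  property and dynamical comparison by~\cite{Nar}.  A free action of any
  countably infinite amenable group on a finite-dimensional compact
  metrisable space is almost finite by~\cite{GL}, and so has both
  properties by~\cite{KS}.  Their conjunction passes to extensions
  by~\cite{Nar}.
\end{proof}

\begin{corollary}
  \label{cor:classifiable}
  For a free minimal action with the uniform Rokhlin property and
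  dynamical comparison, the following are equivalent:
  \begin{enumerate}
  \item \label{en:c1} \(\Cont(X)\rtimes G\) is \(\mathcal Z\)-stable;
  \item \label{en:c2} \(\Cont(X)\rtimes G\) has strict comparison;
  \item \label{en:c3} strict comparison holds in \(\Cont(X)\rtimes G\)
    for positive matrices over \(\Cont(X)\);
  \item \label{en:c4} \(\mdim(X,G)=0\);
  \item \label{en:c5} the action has the small boundary property;
  \item \label{en:c6} the action is almost finite.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Condition~\ref{en:c1} implies~\ref{en:c2} by~\cite{Ror}, and this
  implies~\ref{en:c3}.  Condition~\ref{en:c3} gives
  \(\rc(X\rtimes G)=0\), and hence~\ref{en:c4} by
  Theorem~\ref{the:PT}.  The other steps are known.  With the uniform
  Rokhlin property, \ref{en:c4} implies~\ref{en:c5} by~\cite{Niu21}.
  With dynamical comparison, \ref{en:c5} implies~\ref{en:c6}
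  by~\cite{KS}.  And \ref{en:c6} implies~\ref{en:c1} by~\cite{Kerr}.
\end{proof}

\subsection{AH algebras with diagonal maps}

Let \(A\) be the inductive limit of algebras
\(A_n=\bigoplus_k\Mat_{d_{n,k}}(\Cont(X_{n,k}))\) with compact metric
spaces \(X_{n,k}\) and \(\min_kd_{n,k}\to\infty\).  Assume that the
connecting maps are unital and \emph{diagonal}.  That is, the map
from~\(A_n\) to the \(k\)th summand of~\(A_m\) is
\(a\mapsto\bigoplus_{\lambda\in\Lambda_{n,m,k}}a\circ\lambda\) for a
finite family \(\Lambda_{n,m,k}\) of continuous maps
\(X_{m,k}\to\bigsqcup_iX_{n,i}\), each with values in one
of the spaces~\(X_{n,i}\).  Niu's mean dimension~\cite{Niu14} of this
system, written with metrics instead of open covers, is
\[
  \gamma\defeq\sup_{n,\alpha}\ \lim_{m\to\infty}\ \max_k\
  \frac{\Widim_\alpha(\Lambda_{n,m,k})}{d_{m,k}} .
\]

\begin{corollary}
  \label{cor:AH}
  If \(A\) is simple, then \(\rc(A)=\gamma/2\).
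\end{corollary}

\begin{proof}
  The inequality~\(\le\) is proved in~\cite{Niu14}.  Let \(X\) be the
  projective limit of the spectra
  \(\bigsqcup_kX_{n,k}\times\{1,\dotsc,d_{n,k}\}\) of the diagonal
  subalgebras.  The matrix units of~\(A_n\) define a compact \'etale
  equivalence relation~\(H_n\) on~\(X\).  Its classes of type~\(k\) have
  \(d_{n,k}\) elements.  The increasing union \(H=\bigcup H_n\) is a
  Hausdorff \'etale groupoid with \(\Cst_\ess(H)=\Cst_\red(H)\cong A\).

  Any bounded set~\(K\) lies in some~\(H_n\), and unions of
  \(H_n\)-classes are \((K,0)\)-F\o lner.  Let \(h\) be a large common
  multiple of the numbers~\(d_{n,k}\).  For \(m>n\), bundle the
  \(H_n\)-classes of equal type inside each \(H_m\)-class into sets of
  size~\(h\), following a fixed pattern for each type of \(H_m\)-class.
  The number of points left over in an \(H_m\)-class is bounded
  independently of~\(m\).  So \(H\) has the uniform Rokhlin property, and
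  \(\rc(A)\ge\frac12\mdim(H)\) by Theorem~\ref{the:transfer}.

  It remains to show that \(\gamma\le\mdim(H)\).  Fix \(n\), \(\alpha\)
  and \(M>\mdim(H)\).  The \(H_m\)-classes of type~\(k\) form a family
  over the preimage of \(X_{m,k}\times\{1\}\) in~\(X\).  These families
  become arbitrarily F\o lner as \(m\to\infty\).  So, for large~\(m\),
  the pull-back of \(\Lambda_{n,m,k}\) to this preimage has width at
  most~\(Md_{m,k}\).  By Lemma~\ref{lem:limit}, for all large~\(m'\), the
  same bound holds for its pull-back along each map
  \(X_{m',k'}\to X_{m,k}\) in \(\Lambda_{m,m',k'}\).  Subadditivity gives
  \(\Widim_\alpha(\Lambda_{n,m',k'})\le Md_{m',k'}\).  Hence
  \(\gamma\le M\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{DHZ} T. Downarowicz, D. Huczek and G. Zhang,
  \emph{Tilings of amenable groups}, J. Reine Angew. Math.
  \textbf{747} (2019).

\bibitem{EN} G. A. Elliott and Z. Niu, \emph{The \(\Cst\)-algebra of a
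    minimal homeomorphism of zero mean dimension}, Duke Math. J.
  \textbf{166} (2017).

\bibitem{Gar} E. Gardella, \emph{Classifiability of crossed products},
  arXiv:2610.06586.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation},
  J. Reine Angew. Math. \textbf{639} (2010).

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost
    finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{Haa} U. Haagerup, \emph{Quasitraces on exact
    \(\Cst\)-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can.
  \textbf{36} (2014).

\bibitem{HPS} R. H. Herman, I. F. Putnam and C. F. Skau, \emph{Ordered
    Bratteli diagrams, dimension groups and topological dynamics},
  Internat. J. Math. \textbf{3} (1992).

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{Radius of
    comparison and mean cohomological independence dimension},
  Adv. Math. \textbf{406} (2022).

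\bibitem{Kerr} D. Kerr, \emph{Dimension, comparison, and almost
    finiteness}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the
    small boundary property}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Non-simple purely
    infinite \(\Cst\)-algebras}, Amer. J. Math. \textbf{122} (2000).

\bibitem{KM} B. K. Kwa\'sniewski and R. Meyer, \emph{Essential crossed
    products for inverse semigroup actions: simplicity and pure
    infiniteness}, Doc. Math. \textbf{26} (2021).

\bibitem{KMP} B. K. Kwa\'sniewski, R. Meyer and A. Prasad, \emph{Type
    semigroups for twisted groupoids and a dichotomy for groupoid
    \(\Cst\)-algebras}, arXiv:2502.17190.

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological
    dimension}, Israel J. Math. \textbf{115} (2000).

\bibitem{Nar} P. Naryshkin, \emph{URP, comparison, mean dimension, and
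    sharp shift embeddability}, arXiv:2410.01757.

\bibitem{Niu14} Z. Niu, \emph{Mean dimension and AH-algebras with
    diagonal maps}, J. Funct. Anal. \textbf{266} (2014).

\bibitem{Niu21} Z. Niu, \emph{\(\mathcal Z\)-stability of
    transformation group \(\Cst\)-algebras}, Trans. Amer. Math. Soc.
  \textbf{374} (2021).

\bibitem{Niu22} Z. Niu, \emph{Comparison radius and mean topological
    dimension: Rokhlin property, comparison of open sets, and
    subhomogeneous \(\Cst\)-algebras}, J. Anal. Math. \textbf{146}
  (2022).

\bibitem{Niu24} Z. Niu, \emph{Radius of comparison and mean
    topological dimension: \(\Z^d\)-actions}, Canad. J. Math.
  \textbf{76} (2024).

\bibitem{OAI} OpenAI, \emph{Radius of comparison equals half the mean
    dimension}, preprint, September 2026,
  \url{https://github.com/openai/math}.

\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Ergodic theory of
    amenable group actions.~I: The Rohlin lemma}, Bull. Amer. Math.
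  Soc. \textbf{2} (1980).

\bibitem{Phi} N. C. Phillips, \emph{Large subalgebras},
  arXiv:1408.5546.

\bibitem{Ror} M. R\o rdam, \emph{The stable and the real rank of
    \(\mathcal Z\)-absorbing \(\Cst\)-algebras}, Internat. J. Math.
  \textbf{15} (2004).

\bibitem{Toms} A. S. Toms, \emph{Flat dimension growth for
    \(\Cst\)-algebras}, J. Funct. Anal. \textbf{238} (2006).

\bibitem{Vac} A. Vaccaro, \emph{Stable rank one, tracial local
    homogeneity and uniform property~\(\Gamma\)}, arXiv:2604.24682.

\end{thebibliography}
\end{document}
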